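\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\Ai}{Ai}

\title{Fractional growth rates of quantum invariants for hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed hyperbolic 3-manifold whose $SU(2)$
Witten--Reshetikhin--Turaev invariants grow like the power $1/6$ of the level.
This disproves the growth rate conjecture, which predicts half-integer
exponents. Infinitely many further hyperbolic counterexamples are found among
doubles of manifolds with boundary.
\end{abstract}

\maketitle

\section{Preliminaries}

Let $Y$ be a closed oriented $3$-manifold and $r\geqslant3$ an integer. Denote by
$Z_r(Y)$ its $SU(2)$ Witten--Reshetikhin--Turaev invariant of level $r-2$
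\cite{Wit,RT}, normalized by $Z_r(S^1\times S^2)=1$ and
$Z_r(S^3)=\eta=\sqrt{2/r}\,\sin(\pi/r)$. An \emph{expansion} of $Z_r(Y)$ is an
asymptotic series
\begin{equation}\label{exp}
Z_r(Y)\sim\sum_q e^{2\pi iqr}\sum_{d,j}b_{q,d,j}\,r^d(\log r)^j,\qquad r\to\infty .
\end{equation}
Here $q$ runs over a finite subset of $\mathbb R/\mathbb Z$, the $j\geqslant0$ are
integers, and only finitely many terms have $d$ above any given bound. A nonzero
finite sum $\sum b_qe^{2\pi iqr}$ does not tend to zero, so the coefficients are
unique. The largest $d$ that occurs with a given $q$ is the \emph{growth rate} $d_q$.

The \emph{asymptotic expansion conjecture} asserts that there is an expansion
without logarithms in which the $q$ are Chern--Simons values. The \emph{growth rate
conjecture} \cite[Conjecture 1.2]{And} prescribes the exponents:
$$
d_q=\tfrac12\max\big(\dim H^1(Y,\operatorname{Ad}A)-\dim H^0(Y,\operatorname{Ad}A)\big).
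$$
The maximum is taken over the generic values on the space of flat
$SU(2)$-connections $A$ with Chern--Simons value $q$. In particular, $2d_q$ must be an
integer. This consequence is not affected by a change of $2$-framing or by the
normalization $Z_r(S^3)=1$. We admit logarithms in \eqref{exp} so that our result
does not depend on the exact form of the expansion.

The formula for the exponents goes back to Freed and Gompf \cite{FG} and
Jeffrey \cite{Jef}. It is known for finite order mapping tori \cite{And} and for torus
bundles \cite{AJ}. It agrees with the results on nondegenerate fillings of the
figure-eight knot \cite{CM} and on Seifert homology spheres \cite{Six}, and in
\cite{Six} it is listed as a conjecture. Andersen and Petersen \cite{AP} obtained
expansions of the form \eqref{exp}, with rational exponents allowed, for certain
mapping tori with degenerate flat connections. We know of no closed manifold for
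which a growth rate outside $\frac12\mathbb Z$ has been established.

Below we show that the growth rate conjecture is false. For an explicit closed
hyperbolic manifold $Y$ we prove that
$$
|Z_r(Y)|=\frac{\Gamma(1/3)}{\sqrt3\,(4\pi)^{2/3}}\;r^{1/6}+O(\log r).
$$
For every odd $n\geqslant5$ we also give a closed hyperbolic manifold for which any
expansion has $d_{1/2}=(n-1)/6$. These examples do not contradict the asymptotic
expansion conjecture in the form of \cite{Six}, where all rational exponents are permitted.

The method comes from the computation of the complexity of Paoluzzi--Zimmermann
manifolds by Fominykh and Vesnin \cite{FV}. We use special spines, their true
vertices and $2$-components as in \cite{Mat}. If a special spine has $n$ true
vertices and a single $2$-component, then the state sum for the
$\varepsilon$-invariant collapses to $1+(-1)^n\varepsilon^{1-2n}$, where
$\varepsilon=(1+\sqrt5)/2$. In \cite{FV} this value is compared with a second
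calculation of the same invariant, which gives a contradiction. The
$\varepsilon$-invariant belongs to $r=5$, but the collapse takes place for every $r$
and leaves a sum over one color (cf.\ \cite{FMP}). We evaluate this sum for large $r$
and compare it with the value required by the conjecture.

\section{Manifolds with one-component shadows}

Let $M$ be a compact $3$-manifold, possibly nonorientable, with a special spine $P$
that has $n$ true vertices and one $2$-component. Dually, $M$ has an ideal
triangulation with $n$ tetrahedra and one edge. The Gieseking manifold $G$ is an
example with $n=1$. Orientable examples exist for all $n\geqslant2$ \cite{FMP}.

A regular neighborhood $H$ of the singular graph of $P$ is a handlebody of genus
$n+1$, and $M$ is obtained from $H$ by attaching a $2$-handle along a curve
$K\subset\partial H$. Take the $I$-bundle over $H$ whose total space is orientable. Its
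boundary is $\#^{n+1}(S^1\times S^2)$ and contains $\partial H$. So $K$ is a knot in this
manifold, framed by the surface $\partial H$. Add $g\in\mathbb Z$ full twists to the framing,
perform the surgery, and denote the result by $Y(M,g)$. In the language of
\cite{Tur}, the polyhedron $P$ with gleam $\pm g$ is a shadow of $Y(M,g)$. If $M$ is
orientable, then $Y(M,0)$ is the double of $M$.

\begin{lemma}\label{hyp}
If $9n^2+g^2>\pi^2$, then $Y(M,g)$ is hyperbolic.
\end{lemma}

\begin{proof}
By \cite{CT} (see also \cite{CFMP}), the complement of $K$ is hyperbolic and is glued
from $2n$ regular ideal octahedra. Its cusp has an embedded cross-section tiled by
unit squares. This torus is a rectangle whose sides are the meridian, of length
$2$, and the longitude given by $\partial H$, of length $6n$. So the filling slope has
length $\sqrt{36n^2+4g^2}>2\pi$. The $2\pi$-theorem \cite{BH} and geometrization give the claim.
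\end{proof}

Put $h=\pi/r$, $[m]=\sin mh/\sin h$ and $[m]!=[1]\cdots[m]$. For an integer $c$ with
$0\leqslant3c\leqslant r-2$ we always write
$$
N=2c+1,\qquad \ell=Nh,\qquad X=\min(N,r-N)-1 .
$$
Thus $\ell<2\pi/3$ and $c\leqslant X$. For integers $0\leqslant x,y\leqslant X$ let $W_{xy}$ be the
quantum $6j$-symbol with spins $x,y$ on two opposite edges and spin $c$ on the other four:
\begin{equation}\label{racah}
W_{xy}=\sum_z\frac{(-1)^z\,D_xD_y\,[z+1]!}
{[z-2c-x]!^2\,[z-2c-y]!^2\,[2c+x+y-z]!^2\,[4c-z]!},
\end{equation}
where $D_x=[x]!^2[2c-x]!/[2c+x+1]!$. Put $w_c=[N]\,W_{cc}$.

Turaev's shadow formula \cite[Chapter X]{Tur} (see also \cite{CaM}) says the following
when the $4$-dimensional thickening of a special shadow $P$ has signature zero. The
invariant $Z_r$ equals $\eta^{\chi(P)}$ times a sum over the admissible colorings of
the $2$-components by spins. Every true vertex contributes its $6j$-symbol, and a
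$2$-component with integer spin $c$ and integer gleam $g$ contributes
$[2c+1]e^{\pm2\pi igc(c+1)/r}$. The sign depends on the orientation, and we orient
$Y(M,g)$ so that it is $+$.

In our case the only $2$-component passes three times along each triple line. Hence
$H_2(P;\mathbb Z)=0$, and the signature vanishes. A coloring is a single spin $c$ such
that $(c,c,c)$ is admissible, which means that $c$ is an integer and $3c\leqslant r-2$.
Since $\chi(P)=1-n$, we obtain
\begin{equation}\label{sum}
Z_r(Y(M,g))=\eta^{1-n}\sum_{0\leqslant 3c\leqslant r-2}[N]^{1-n}\,w_c^{\,n}\,e^{2\pi igc(c+1)/r}.
\end{equation}
For $r=5$ and $g=0$ the sum in \eqref{sum} is $1+(-1)^n\varepsilon^{1-2n}$, the value used in \cite{FV}.

\section{Calculating the $6j$-symbols}

Asymptotic formulas for $w_c$ are known when $r=\infty$ \cite{Rob} and when the limit of
$\ell$ is fixed \cite{TW,MP}. To sum over $c$ we need error bounds that are uniform in
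$\ell$. We derive them from a three-term recurrence, following the idea of Schulten
and Gordon \cite{SG}. From now on $r$ is large, $\delta$ is a small fixed positive
number, and the constants in $O$, $\lesssim$ and $\asymp$ do not depend on $r$, $c$, $x$. Put
$$
B(s)=\frac12\Big(1-\frac{\cos^2\ell}{\cos^2s}\Big),\qquad
\gamma_x=\frac{\cos^2\ell}{\cos xh\,\cos(x+1)h},
$$
$$
\beta_x=B(xh)\Big(1-\frac{\sin^2h}{\sin^22xh}\Big)^{-1/2}\quad(1\leqslant x\leqslant X),
\qquad\beta_0=\beta_{X+1}=0 .
$$
If $\ell=\pi/2$, we set $\gamma_X=0$. Let $J$ be the symmetric tridiagonal matrix with diagonal
$\gamma_0,\dots,\gamma_X$ and positive off-diagonal entries $\beta_1,\dots,\beta_X$.

\begin{lemma}\label{rec}
The eigenvalues of $J$ are $\cos(2y+1)h$, $0\leqslant y\leqslant X$. The vector
$v_x=(-1)^{x+c}[N]\sqrt{[2x+1]}\,W_{xc}$ satisfies
\begin{equation}\label{jac}
\beta_{x+1}v_{x+1}+\beta_xv_{x-1}=(\cos\ell-\gamma_x)v_x ,
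\end{equation}
and $v_0=1$, $v_c=\sqrt{[N]}\,w_c$, $\sum_xv_x^2=[N]$.
\end{lemma}

\begin{proof}
We may assume that $c\geqslant1$. The matrix $(\sqrt{[2x+1][2y+1]}\,W_{xy})$ is orthogonal.
Up to signs of rows and columns, it relates the two standard bases of the TQFT
space of a sphere with four points of spin $c$. The curve operator that is diagonal in
the second basis, with eigenvalues $-2\cos(2y+1)h$, is tridiagonal in the first one
\cite[Sections 2 and 3]{MP}. So the functions $p^y(x)=(-1)^{x+y}[N]W_{xy}$ are
eigenfunctions of a tridiagonal operator $L$, self-adjoint for the weight $[2x+1]$,
with eigenvalues
$$
[y][y+1]=\frac{\cos h-\cos(2y+1)h}{2\sin^2h}.
$$
Formula \eqref{racah} gives $p^y(0)=p^0(x)=1$ and
$p^1(x)=([N]^2-[x]^2-[x+1]^2)/([N]^2-1)$. Since $Lp^0=0$, we can write
$$
[2x+1]\,(Lp)(x)=a_{x+1}\big(p(x)-p(x+1)\big)+a_x\big(p(x)-p(x-1)\big)
$$
with $a_0=a_{X+1}=0$. By the identity $[m]^2-[k]^2=[m+k][m-k]$, the equation
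$Lp^1=[2]p^1$ becomes
$$
[2x+2]a_{x+1}-[2x]a_x=\big([x+1]^2-[x]^2\big)\big([N]^2-[x]^2-[x+1]^2\big).
$$
Thus $a_x=[x]^2([N]^2-[x]^2)/[2x]$. In the coordinates $\sqrt{[2x+1]}\,p(x)$ the operator
$\cos h-2\sin^2h\cdot L$ has matrix $J$. The value of $\sum v_x^2$ follows from orthogonality.
\end{proof}

Put $\ell_*=\arccos(-1/3)$ and $s_x=(x+\frac12)h$, so that $s_c=\ell/2$. Define
$$
\omega(s)=2-\frac{1-\cos\ell}{2B(s)},\qquad \cos\alpha(s)=\omega(s)-1,
$$
where $\alpha(s)\in(0,\pi)$ is defined when $\omega(s)>0$.

Suppose that $\ell\leqslant\ell_*+\delta$ and $0\leqslant s\leqslant0.6\,\ell$. Then $B/\ell^2$ and $\omega$
are smooth functions of $(s/\ell,\ell)$, up to $\ell=0$, and $B\asymp\ell^2$. The function $\omega$
is even in $s$ and does not increase for $s\geqslant0$. We have
$\cos\alpha(0)=\cos\ell/(1+\cos\ell)$, so $\omega(0)\asymp1$ and $\alpha\geqslant\pi/3$. Hence
$\sin\alpha\asymp\omega^{1/2}$. At every zero of $\omega$ its derivative with respect to $s/\ell$ is
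negative, and by compactness this derivative is bounded away from zero wherever
$\omega$ is small. Write $\omega_x=\omega(s_x)$ and
$$
u_x=\Big(\frac{B(s_x)}{B(0)}\Big)^{1/2}v_x,\qquad
\psi_x=\frac1{\sqrt{\sin\alpha(s_x)}}\exp\Big(\frac ih\int_0^{s_x}\alpha(s)\,ds-\frac{\pi i}4\Big).
$$
We have $\beta_x=\sqrt{B(s_{x-1})B(s_x)}\,(1+O(x^{-2}))$ and $\gamma_x=1-2B(s_x)+O(h^2)$.
Therefore, for large $x$ in this range, \eqref{jac} gives
\begin{equation}\label{ueq}
u_{x+1}+u_{x-1}=2(\omega_x-1)u_x+O(x^{-2})(|u_{x-1}|+|u_x|).
\end{equation}

\begin{lemma}\label{wkb}
Let $\ell\leqslant\ell_*+\delta$ and let $N$ be large. If $x\geqslant\sqrt N$, $s_x\leqslant0.55\,\ell$ and
$\omega_x\geqslant\delta N^{-2/3}$, then
$$
u_x=\frac2{\sqrt\pi}\operatorname{Re}\psi_x+O\Big(\omega_x^{-1/4}\big(N^{-1/2}+N^{-1}\omega_x^{-3/2}\big)\Big),
\qquad u_x+u_{x+1}=O(\omega_x^{1/4}).
$$
\end{lemma}

\begin{proof}
First let $x\leqslant\sqrt N+2$. Divide \eqref{jac} by $B(0)$. Up to errors $O((x+1)^2/N^2)$ in the
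coefficients, we get the recurrence for $\sqrt{2x+1}\,P_x(\cos\alpha(0))$, where $P_x$ is the
Legendre polynomial. The transfer matrices of the latter recurrence differ by
$O(x^{-2})$ from a constant elliptic matrix, so their products are uniformly bounded.
The errors add up to $O(N^{-1/2})$, whence
$$
v_x=\sqrt{2x+1}\,P_x(\cos\alpha(0))+O(N^{-1/2}).
$$
Laplace's formula \cite[Theorem 8.21.2]{Sz} states that
$$
P_x(\cos\alpha)=\Big(\frac2{\pi x\sin\alpha}\Big)^{1/2}\cos\Big(\big(x+\tfrac12\big)\alpha-\frac\pi4\Big)+O(x^{-3/2})
$$
uniformly on compact subsets of $(0,\pi)$. Also $\alpha(s_x)=\alpha(0)+O(x^2/N^2)$. So
\begin{equation}\label{start}
u_x=\frac2{\sqrt\pi}\operatorname{Re}\psi_x+O(N^{-1/2})\qquad\text{for }\sqrt N\leqslant x\leqslant\sqrt N+2 .
\end{equation}

Now let $x$ be as in the statement, and put $k=N\omega_x\gtrsim N^{1/3}$. On
$[s_{x-1},s_{x+1}]$ we have $|h\alpha'|\lesssim k^{-1}\sin\alpha$ and $|h^2\alpha''|\lesssim k^{-2}\sin\alpha$.
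By Taylor's formula at $s_x$,
$$
\psi_{x\pm1}/\psi_x=e^{\pm i\alpha}\big(1\mp\tfrac12h\alpha'\cot\alpha+\tfrac i2h\alpha'+O(k^{-2})\big).
$$
The first order terms cancel in the sum, so
$$
\psi_{x+1}+\psi_{x-1}=\big(2(\omega_x-1)+O(k^{-2})\big)\psi_x,\qquad
I_x:=\operatorname{Im}(\psi_{x+1}\overline{\psi_x})=1+O(k^{-1}).
$$
Put $z_x=u_{x+1}\psi_x-u_x\psi_{x+1}$. Since $u$ is real,
\begin{equation}\label{back}
I_xu_x=-\operatorname{Im}(z_x\overline{\psi_x}),\qquad
I_xu_{x+1}=-\operatorname{Im}(z_x\overline{\psi_{x+1}}).
\end{equation}
Together with \eqref{ueq}, this gives
$$
|z_x-z_{x-1}|\lesssim(x^{-2}+N^{-2}\omega_x^{-2})\,\omega_x^{-1/2}\,|z_{x-1}|.
$$
By the properties of $\omega$ listed above, the sum of these coefficients from $\sqrt N$ to $x$
is $O(N^{-1/2}+N^{-1}\omega_x^{-3/2})$, which is bounded. Starting from \eqref{start}, we get
$$
z_x=-2i/\sqrt\pi+O(N^{-1/2}+N^{-1}\omega_x^{-3/2}).
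$$
The first claim now follows from \eqref{back}. The second one follows from
$u_x+u_{x+1}=z_x/\psi_x+u_x(1+\psi_{x+1}/\psi_x)$, since $|1+\psi_{x+1}/\psi_x|\lesssim\omega_x^{1/2}$.
\end{proof}

For $0<\ell<\ell_*$ put $C=\cos(\ell/2)$, $S=\sin(\ell/2)$ and
$$
\theta(\ell)=\alpha(\ell/2),\qquad F(\ell)=\int_0^{\ell/2}\alpha(s)\,ds,\qquad
A(\ell)=C\,S^{-1/2}(3C^2-1)^{-1/4}.
$$
Then $\cos\theta=\cos\ell/(1+2\cos\ell)$, so $\theta$ is the dihedral angle of the regular
spherical tetrahedron with edge length $\ell$. We claim that
\begin{equation}\label{F}
F'=3\theta-\pi,\qquad
\theta'=\frac1{1+2\cos\ell}\Big(\frac{1-\cos\ell}{1+3\cos\ell}\Big)^{1/2}.
\end{equation}
The second formula is immediate. For the first, put $R=(C^2\cos^2s-\cos^2\ell)^{1/2}$. Then
$\tan(\alpha/2)=S\cos s/R$, and differentiation shows that
$$
\frac{\partial\alpha}{\partial\ell}=\frac{\partial}{\partial s}
\Big(\arctan\frac{C\sin s}{R}-2\arctan\frac{\cos\ell\,\sin s}{2CR}\Big).
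$$
At $s=\ell/2$ the two arctangents equal $\theta/2$ and $\pi/2-\theta$. So
$F'=\theta/2+\theta/2-(\pi-2\theta)$, as claimed.

\begin{lemma}\label{six}
Put $\tau=r^{2/3}(\ell-\ell_*)$.
\begin{enumerate}
\item[(a)] If $\tau\leqslant-1$, then
$$
w_c=2r^{-1/2}A(\ell)\Big(\cos\Big(\frac{F(\ell)}h-\frac\pi4\Big)+O\big(N^{-1/2}+|\tau|^{-3/2}\big)\Big).
$$
\item[(b)] If $\tau\geqslant-1$, then $|w_c|\lesssim r^{-1/3}(2+\tau)^{-2}$.
\item[(c)] There are constants $\kappa_1,\kappa_2>0$ such that
$(-1)^rr^{1/3}w_c=\kappa_1\Ai(\kappa_2\tau)+o(1)$ uniformly for bounded $\tau$, where $\Ai$ is the
Airy function.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded $N$, part (a) holds because $|w_c|\leqslant1$ and $r^{-1/2}A(\ell)\asymp1$. For large $N$
it is Lemma~\ref{wkb} with $x=c$, because
$$
\omega_c=\frac{2(3C^2-1)}{4C^2-1}\asymp\ell_*-\ell,\qquad
\frac{B(0)}{B(\ell/2)\sin\theta}=\frac{2C^3}{\sqrt{3C^2-1}} .
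$$

Let $|\ell-\ell_*|\leqslant\delta$. Then $N\asymp r$, and $\omega$ has a simple zero
$s_*=(x_*+\frac12)h$ near $\ell/2$. Put
$$
\mu=|2h\,\omega'(s_*)|^{-1/3}\asymp r^{1/3},\qquad \xi=\frac{x-x_*}{\mu},\qquad
y_x=(-1)^x\mu^{-1/2}u_x .
$$
The index $x=c$ corresponds to $\xi=(\kappa_2+O(\ell-\ell_*))\tau$ with a constant $\kappa_2>0$. For
bounded $\xi$, equation \eqref{ueq} reads
\begin{equation}\label{airy}
\mu^2(y_{x+1}-2y_x+y_{x-1})=\xi y_x+o(1)(|y_{x-1}|+|y_x|).
\end{equation}
By Lemma~\ref{wkb}, $y_x$ and $\mu(y_{x+1}-y_x)$ are bounded near $\xi=-2$. By \eqref{airy} and
the discrete Gronwall inequality, they are bounded on every bounded interval of $\xi$. So
$|v_x|\lesssim r^{1/6}$ there. This proves (b) for bounded $\tau$.

Next let $\ell_*-\delta\leqslant\ell<2\pi/3$. Put $\tilde v_x=(-1)^xv_x$ and
$f_x=\beta_x(\tilde v_{x-1}-\tilde v_x)$. By \eqref{jac},
$$
f_x=\sum_{j=x}^XV_j\tilde v_j,\qquad V_j=\gamma_j-\cos\ell-\beta_j-\beta_{j+1}.
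$$
For $j\asymp r$ we have $V_j=V(s_j)+O(h^2)$, where $V=1-\cos\ell-4B=-2B\omega$ increases with
$s$. Suppose that $V_j>0$ for $x_0\leqslant j\leqslant X$. Downward induction shows that on this
segment $\tilde v_j$ and $f_j$ have the sign of $\tilde v_X\neq0$, and that $|v_j|$ decreases with
$j$. If $|\ell-\ell_*|\leqslant\delta$, this applies to all $j\geqslant x_*+1$.

Let $\tau$ be large and positive, and put $m=\lfloor\delta r(\ell-\ell_*)\rfloor$. Since
$V(\ell/2)=(1-\cos\ell)(C^{-2}-3)\asymp\ell-\ell_*$, we have $V_j\gtrsim\ell-\ell_*$ for
$j\geqslant c-2m$. Hence $|f_x|\gtrsim m(\ell-\ell_*)|v_c|$ for $c-2m<x\leqslant c-m$. Summing over these $x$ gives
$$
|v_{c-2m}|\gtrsim m^2(\ell-\ell_*)|v_c|\asymp\tau^3|v_c| .
$$
If $\ell\leqslant\ell_*+\delta$, then $|v_{c-2m}|\lesssim r^{1/6}$ by monotonicity. Otherwise
$|v_{c-2m}|\leqslant\sqrt{[N]}\lesssim r^{1/6}\tau$. In both cases (b) follows.

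Finally, let $\tau$ be bounded. By \eqref{airy}, any sequence of the functions $\xi\mapsto y_x$
with $r\to\infty$ has a subsequence that converges locally uniformly to a solution of $y''=\xi y$.
By monotonicity the limit is bounded at $+\infty$, so it equals $\kappa\Ai$ for some real
$\kappa$. For fixed $\xi<0$ we have $\pi-\alpha=(1+o(1))|\xi|^{1/2}/\mu$. So by Lemma~\ref{wkb} the limit
oscillates at $-\infty$ with amplitude asymptotic to $2\pi^{-1/2}|\xi|^{-1/4}$. Thus $|\kappa|=2$.

The vector $v$ belongs to the $(c+1)$-st largest eigenvalue of $J$. By Sturm's
oscillation theorem it has exactly $c$ sign changes, so $v_X$ has sign $(-1)^c$. Since
$X=r-N-1\equiv r\pmod2$, the numbers $y_x$ have sign $(-1)^{c+r}$ for $x\geqslant x_*+1$. Hence
$u_c=(-1)^r\mu^{1/2}(2\Ai(\kappa_2\tau)+o(1))$, which gives (c).
\end{proof}

\section{Calculating the growth rates}

\begin{theorem}
The closed manifold $Y=Y(G,3)$ is hyperbolic, and
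$$
Z_r(Y)=\frac{\Gamma(1/3)}{\sqrt3\,(4\pi)^{2/3}}\;e^{-\pi i(r+3)/4}\;r^{1/6}+O(\log r).
$$
\end{theorem}

\begin{proof}
Hyperbolicity follows from Lemma~\ref{hyp}. Formula \eqref{sum} with $n=1$ and $g=3$ gives
$$
Z_r(Y)=e^{-3ih/2}\sum_cw_c\,e^{3i\ell^2/2h}.
$$
Consecutive values of $\tau$ differ by $2\pi r^{-1/3}$. So by Lemma~\ref{six}(b) the terms with
$\tau>-1$ contribute $O(1)$. For $\tau\leqslant-1$ we have
\begin{equation}\label{amp}
r^{-1/2}A(\ell)\asymp N^{-1/2}\ \ (\ell\leqslant1),\qquad
r^{-1/2}A(\ell)\asymp r^{-1/3}|\tau|^{-1/4}\ \ (\ell\geqslant1).
\end{equation}
Hence the error terms of Lemma~\ref{six}(a) add up to $O(\log r)$, and
$$
e^{3ih/2}Z_r(Y)=e^{-\pi i/4}T_++e^{\pi i/4}T_-+O(\log r),
$$
where
$$
T_\pm=r^{-1/2}\sum_{\tau\leqslant-1}A(\ell)\,e^{i\Psi_\pm(\ell)/h},\qquad
\Psi_\pm=\tfrac32\ell^2\pm F(\ell).
$$
By \eqref{F},
$$
\Psi_\pm'=3\ell\pm(3\theta-\pi),\qquad\Psi_\pm''=3(1\pm\theta').
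$$
The function $\theta'$ increases strictly from $0$ to $\infty$, and $\theta'(\pi/2)=1$. So
$\Psi_+''$ has no zeros, and $\Psi_-''$ vanishes only at $\ell=\pi/2$.

We use van der Corput's estimates \cite[Chapter V, \S4]{Zyg} for a real function $f$ with
monotone derivative on an interval.
\begin{enumerate}
\item[(i)] If $|f'|\leqslant\pi$, then $\sum e^{if(c)}=\int e^{if(c)}dc+O(1)$. If also
$|f'|\geqslant\lambda>0$, the sum is $O(1/\lambda)$.
\item[(ii)] If $|f''|\geqslant\lambda>0$ and $f'$ is bounded by a fixed constant, the sum is $O(1+\lambda^{-1/2})$.
\end{enumerate}
We apply them to $f=\Psi_\pm/h$ as a function of $c$, so that $f'=2\Psi_\pm'$ and
$f''=4h\Psi_\pm''$. The amplitude $A$ is inserted by partial summation. There are four regions.
\begin{enumerate}
\item[(1)] Let $\ell\leqslant\delta$. Here $|f'|$ is close to $6\arccos(1/3)-2\pi\approx1.10$. By (i) and
\eqref{amp} the contribution is $O(1)$.
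\item[(2)] Let $\ell\geqslant\ell_*-\delta$. On a dyadic interval where $\ell_*-\ell\asymp D$ we have
$A\asymp D^{-1/4}$ and $|f''|\asymp hD^{-1/2}$. By (ii) this interval contributes $O(1)$. There are
$O(\log r)$ such intervals.
\item[(3)] Let $\delta<\ell<\ell_*-\delta$, and in the case of $T_-$ let $|\ell-\pi/2|>\delta$. Here
$|f''|\asymp h$, and by (ii) the contribution is $O(1)$.
\item[(4)] It remains to treat the part of $T_-$ with $\ell=\pi/2+t$, $|t|\leqslant\delta$.
\end{enumerate}
At $\ell=\pi/2$ we have $\alpha\equiv\pi/2$, $F=\pi^2/8$, $\theta=\pi/2$, $\theta''=4$ and $A=1$. Therefore
$$
\Psi_-(\pi/2+t)=\frac{\pi^2}4+\pi t+E(t),\qquad E(t)=-2t^3+O(t^4).
$$
Since $t/h=N-r/2$ and $N$ is odd, the first two terms give the factor
$$
e^{\pi ir/4}\,e^{\pi i(N-r/2)}=-e^{-\pi ir/4},
$$
which does not depend on $c$. Apply (i) to $E/h$ on each side of $t=0$, and then make
the smooth change of variable $E(t)=-2\sigma^3$. As
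$\int_{\mathbb R}e^{-i\sigma^3}d\sigma=\Gamma(1/3)/\sqrt3$, we get
\begin{align*}
\sum_{|t|\leqslant\delta}A\,e^{iE/h}
&=\frac1{2h}\int_{-\delta}^{\delta}A(\pi/2+t)\,e^{iE(t)/h}dt+O(1)\\
&=\frac1{2h}\Big(\frac h2\Big)^{1/3}\frac{\Gamma(1/3)}{\sqrt3}+O(h^{-1/3}).
\end{align*}
Multiplying by $-e^{\pi i/4}e^{-\pi ir/4}r^{-1/2}$ and substituting $h=\pi/r$, we obtain the
stated formula.
\end{proof}

For the doubles the fractional exponent comes from the value $\ell_*$, and it is hidden
under larger terms with $q=0$. We remove them with the difference operator
$\Delta S_r=S_{r+1}-S_r$.

\begin{prop}
Let $M$ be orientable and have a special spine with one $2$-component and $n$ true
vertices, where $n\geqslant5$ is odd. Then the double $Y(M,0)$ is hyperbolic, and the
sequence $S_r=\eta^{n-1}Z_r(Y(M,0))$ satisfies
$$
\Delta^{20n}S_r=(-1)^r(K_n+o(1))\,r^{-4(n-1)/3},\qquad K_n>0 .
$$
In particular, any expansion of $Z_r(Y(M,0))$ has $d_{1/2}=(n-1)/6$.
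\end{prop}

\begin{proof}
Hyperbolicity follows from Lemma~\ref{hyp}. By \eqref{sum}, $S_r=\sum_c[N]^{1-n}w_c^n$. Split each of
$S_r,\dots,S_{r+20n}$ at the same point $N=r^{39/40}$.

Consider first the terms with $N>r^{39/40}$. By Lemma~\ref{six}(a) and \eqref{amp}, those with
$\ell\leqslant1$ contribute
$$
O\big(r^{-\frac{39}{40}(\frac{3n}2-2)}\big)=o\big(r^{-4(n-1)/3}\big),
$$
since $n\geqslant5$. For $\ell\geqslant1$ we have $|w_c|\lesssim r^{-1/3}(1+|\tau|)^{-1/4}$. By
Lemma~\ref{six}(c) and dominated convergence, these terms contribute
$$
(-1)^r\,r^{-4(n-1)/3}\Big(K_n'\int_{\mathbb R}\Ai(\xi)^n\,d\xi+o(1)\Big),\qquad K_n'>0 .
$$
The integral is positive. Indeed, at a zero $a$ of $\Ai$ compare $p(t)=|\Ai(a+t)|$ with
$\tilde p(t)=|\Ai(a-t)|$ for $t>0$. Up to the first zero of either function,
$(p'\tilde p-p\tilde p')'=2tp\tilde p>0$. So $\tilde p<p$ until $\tilde p$ vanishes. Thus the integrals of
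$|\Ai|^n$ over successive arches decrease from right to left, and the rightmost arch is
positive. The operator $\Delta^{20n}$ multiplies the leading term just found by $2^{20n}$.

Now let $N\leqslant r^{39/40}$, so that $X=N-1$. Fix $c$ and regard $h$ as a variable. The
entries of $(1-J)/h^2$ are holomorphic functions of $\zeta=h^2$, of size $O(N^2)$, in the disc
$|\zeta|<\delta N^{-2}$. By Cauchy's inequality their derivatives are $O(N^4)$ in the disc of half
this radius. At $\zeta=\pi^2/r^2$ the matrix is real symmetric. By Lemma~\ref{rec}, its
eigenvalue $(1-\cos\ell)/h^2$ lies at distance $\gtrsim N$ from the others. So in a disc of
radius $\asymp N^{-3}$ about this point the corresponding spectral projector $\Pi$ is holomorphic
and differs from its initial value by at most $1/2$ in norm.

Put $e=v/\sqrt{[N]}$. Then $\Pi e/(e^{\mathsf T}\Pi e)^{1/2}$ is a bounded holomorphic continuation of
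$e$. For real $\zeta$ it is a unit eigenvector with the same position in the spectrum. Its
coordinate with index $0$ cannot vanish, so it stays positive. Therefore its coordinate
with index $c$ is a continuation of $w_c$. It follows that $[N]^{1-n}w_c^n$, as a function of
the level, is holomorphic and $O(N^{1-n})$ in a disc of radius $\asymp r^{3/40}$ about $r$. By
Cauchy's inequality its difference of order $20n$ is $O(N^{1-n}r^{-3n/2})$. The sum of these
terms is $o(r^{-4(n-1)/3})$, and the first formula is proved.

Suppose that $Z_r(Y(M,0))$ has an expansion. Then so do $S_r$ and $\Delta^{20n}S_r$. The operator
$\Delta$ multiplies the leading term with $q=1/2$ by $-2$, and $\eta^{1-n}\asymp r^{3(n-1)/2}$. By
uniqueness of the coefficients,
$d_{1/2}=\frac32(n-1)-\frac43(n-1)=\frac16(n-1)$.
\end{proof}

By the Theorem, the largest growth rate in any expansion of $Z_r(Y(G,3))$ is $1/6$. The
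number $(n-1)/6$ in the Proposition is not in $\frac12\mathbb Z$ when $n\not\equiv1\pmod3$. Also
$b_1(Y(M,0))\geqslant b_1(M)=n$, so these doubles form an infinite family.

\begin{corollary}
The growth rate conjecture fails for infinitely many closed hyperbolic $3$-manifolds,
even if logarithms and arbitrary real exponents are allowed in the expansion.
\end{corollary}

\end{document}
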